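\documentclass[a4paper,english]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb,a4wide}

\newtheorem{theo}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lem}{Lemma}
\newtheorem{coro}{Corollary}
\newtheorem{Def}{Definition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\tsup}{tsup}
\DeclareMathOperator{\re}{Re}

\begin{document}

\title{A universal spectral gap for analytic compact group extensions of expanding maps}
\author{Claude}
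\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider extensions of an expanding map of the torus $\T^d$ by a compact connected Lie group. Let $E_{min}>1$ be the minimal expansion rate. For circle extensions of circle maps, it is known from the work of Tsujii and Faure that the high frequency Ruelle resonances lie in the disc of radius $1/\sqrt{E_{min}}+o(1)$, under a generic hypothesis called partial captivity. We show that real analytic maps need no genericity, in any dimension and for any group. Either the map has one of two explicit degeneracies, and the essential spectral radius of its transfer operator on Sobolev spaces is $1$, or this radius is at most $1/\sqrt{E_{min}}$. The bound is optimal, and for $d=1$ we compute the radius exactly. The proof counts the intersections between the sheets of the trapped set with the help of an invariant measure.
\end{abstract}
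\footnotetext{2020 Mathematics Subject Classification: 37D30, 37C30, 37A35, 81Q20.

Keywords: transfer operator, Ruelle resonances, compact group extension, trapped set, folding entropy.}

\tableofcontents

\section{Introduction}

The long time behavior of a chaotic map is read in the spectrum of its transfer operator. For a smooth expanding map, the essential spectrum can be confined to an arbitrarily small disc by a suitable choice of function space. The eigenvalues which remain outside, the Ruelle resonances, give an asymptotic expansion of the correlation functions \cite{Rue89}. If the map has a neutral direction, as the time one map of a flow does, oscillations in that direction are not smoothed by the dynamics. They can only decay by interference between different trajectories, and one would like to know how fast this happens.

Compact group extensions $f(x,g)=(E(x),\tau(x)g)$ of an expanding map $E$ are the basic model for this question. In 2002 Dolgopyat \cite{Dol02} proved that they are generically exponentially mixing. For circle and torus extensions, Butterley and Eslami \cite{BE17} and Chen and Hu \cite{CH} showed that the only obstruction is cohomological. In these results the spectral gap depends on $\tau$ and may be very small.

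A gap which does not depend on $\tau$ was found by Tsujii \cite{Tsu08} for generic suspensions of $x\mapsto kx$. Faure \cite{Fau11} explained it by semiclassical analysis. For a circle extension of a circle map, he showed that the resonances of high frequency have modulus at most $1/\sqrt{E_{min}}+o(1)$ if the map is \emph{partially captive}. This means that, among the $k^n$ trajectories of length $n$ issued from any point of the cotangent space, only $e^{o(n)}$ stay in a fixed compact set. Nakano, Tsujii and Wittsten \cite{NTW16} proved that this hypothesis is generic. The semiclassical method was extended to $SU(2)$ by Arnoldi \cite{Arn12}, and to open maps in \cite{AFW17,FW17}.

Partial captivity involves all points and all times, and the genericity theorems do not tell whether a given map has it. To our knowledge it has not been verified even for the example $E(x)=2x$, $\tau(x)=e^{i\cos 2\pi x}$ whose spectrum is computed in \cite{Fau11}. For this kind of example, Shen \cite{She18} checked a related finite time transversality inequality by explicit estimates.

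In this paper we settle the question for real analytic maps, in every dimension and for every compact connected Lie group. Theorem \ref{th:ess} says that the essential spectral radius is either $1$ or at most $1/\sqrt{E_{min}}$, and it describes the maps for which it is $1$. Theorem \ref{th:sc} is the semiclassical version, with a bound which is better than the one of \cite{Fau11} for nonlinear maps. Both follow from Theorem \ref{th:captive}: every non degenerate analytic map is partially captive.

\paragraph{An entropy approach to the trapped set:}

Here is the idea for a circle extension of a circle map. The trapped set is a union of curves, one for each infinite past. If partial captivity fails, there is an invariant measure for which a typical point lies on $e^{n\Phi}$ curves, with $\Phi>0$, when curves are distinguished by $n$ steps of their past. Let $h$ be the entropy of this measure. There are $e^{nh}$ typical curves. Each of them carries $e^{nh}$ typical points, distinguished by $n$ steps of their future. Since the cotangent dynamics preserves area, the two resolutions are the same. Two distinct analytic curves meet at finitely many points, so a given curve is met by $e^{n(h+\Phi)}$ others. This forces $\Phi=0$.

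Tangencies, which are the usual difficulty, cost nothing in this count. The measure provides \emph{exact} intersection points, and at such a point some derivative of the difference of the two curves has a simple zero.

This double counting is of the kind used for projection theorems since Kaufman \cite{Kau68}. The use of finite order vanishing in analytic families appears in Hochman's work \cite{Hoc14}. The fact that distinct pasts give distinct curves, for scalar cocycles over circle maps, is due to Ren and Shen \cite{RS21} and to Gao and Shen \cite{GS}, who used it to prove that optimizing measures have zero entropy. We take from \cite{GS} the use of the group structure on the set of pasts. In higher dimension distinct pasts may give the same sheet of the trapped set, and we need a different argument, given in Section \ref{sec:sheets}. For non abelian groups we also use an elementary case of the invariance principle of Ledrappier and Avila--Viana \cite{Led86,AV10}.

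\section{Model and results}

\subsection{A compact group extension of an expanding map}

Let $E$ be a map of $\T^d=\R^d/\Z^d$ such that
\[
E_{min}:=\min_{x,\ |v|=1}|DE(x)v|>1 .
\]
Every point has the same number $k$ of preimages. We put $J:=\log|\det DE|$, and we fix a smooth function $\lambda\geq\log E_{min}$ on $\T^d$ with
\[
|DE(x)v|\geq e^{\lambda(x)}|v|\qquad\text{for all }x,v .
\]
One may take $\lambda=\log E_{min}$. \textbf{If $d=1$ we always take $\lambda=J$.} For a real function $W$ on $\T^d$, we write $\Pr(W)$ for its topological pressure, and $\tsup(W)$ for the maximum of $\int W\,d\mu$ over the $E$-invariant probability measures $\mu$. Let
\[
\lambda_{min}:=-\tsup(-\lambda)\geq\log E_{min}.
\]
For $d=1$ this is the minimal Lyapunov exponent of $E$.

Let $G$ be a compact connected Lie group of positive dimension, realized as a group of unitary matrices. Its Lie algebra $\fg$ carries an $\Ad$-invariant scalar product. Given $\tau:\T^d\to G$, we define a map on $M:=\T^d\times G$ by
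\begin{equation}\label{eq:f}
\boxed{f(x,g)=\big(E(x),\tau(x)g\big)}
\end{equation}
\textbf{Unless stated otherwise, $E$ and $\tau$ are real analytic.} We write $\beta:=d\tau\,\tau^{-1}$, which is a $\fg$-valued one-form. The model of \cite{Fau11} is $d=1$, $G=U(1)$ and $\tau=e^{i\tau_0}$ with a real function $\tau_0$.

\begin{Def}\label{def:deg}
The map $f$ is \textbf{degenerate} if one of the following holds.
\begin{itemize}
\item[(a)] There are a non constant $\psi\in C^\infty(M)$ and a number $\theta$ with $|\theta|=1$ such that $\psi\circ f=\theta\psi$.
\item[(b)] There are $q\neq0$ in the center of $\fg$ and a smooth closed one-form $s$ on $\T^d$ such that $\langle q,\beta\rangle=E^*s-s$.
\end{itemize}
\end{Def}

For $\tau=e^{i\tau_0}$, the map is degenerate if and only if $\tau_0$ is cohomologous to a constant. For semisimple $G$, every topologically transitive $f$ is non degenerate. See Appendix \ref{app}.

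\subsection{Transfer operator and reduced transfer operators}

For a potential $V\in C^\infty(\T^d,\C)$, the \textbf{transfer operator} is
\[
\boxed{(\hat F_V\psi)(x,g):=e^{V(x)}\psi(f(x,g))}
\]
and we write $\hat F:=\hat F_0$. It acts on the Sobolev spaces $H^{-m}(M)$, $m\geq 0$. The $L^2$-adjoint of $\hat F$ is the Perron--Frobenius operator, which acts on $H^m(M)$. We write $r_{ess}$ for the essential spectral radius.

Let $\rho$ be an irreducible unitary representation of $G$. On functions $\varphi(x)\rho(g)v$, where $\varphi(x)$ is a row vector and $v$ a constant column vector, $\hat F_V$ acts by the \textbf{reduced transfer operator}
\[
\hat F_{V,\rho}\,\varphi:=e^{V}(\varphi\circ E)\,\rho(\tau).
\]
For $G=U(1)$, $\rho(g)=g^\nu$ and $V=0$, this is the operator $\hat F_\nu$ of \cite{Fau11}. The essential spectral radius of $\hat F_{V,\rho}$ on $H^{-m}(\T^d)$ tends to $0$ as $m\to\infty$. The eigenvalues outside this radius do not depend on $m$ and are the \textbf{Ruelle resonances} \cite{Rue89,Fau11}. We denote by $r_s(\hat F_{V,\rho})$ their largest modulus, or $0$ if there are none. The \textbf{semiclassical limit} $\rho\to\infty$ means that $\rho$ leaves every finite set of equivalence classes.

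\subsection{Main results}

\begin{theo}\label{th:ess}\textbf{Dichotomy for the spectral gap.}
Let $f$ be real analytic and let $m\geq1/2$. Consider $\hat F:H^{-m}(M)\to H^{-m}(M)$. If $f$ is degenerate, then $r_{ess}(\hat F)=1$. Otherwise
\begin{equation}\label{eq:main}
\boxed{r_{ess}(\hat F)\leq e^{-\lambda_{min}/2}\leq\frac1{\sqrt{E_{min}}}}
\end{equation}
and the first inequality is an equality if $d=1$.
\end{theo}

\begin{theo}\label{th:sc}\textbf{Resonances in the semiclassical limit.}
Let $f$ be real analytic and non degenerate, and let $V\in C^\infty(\T^d,\R)$. Then
\begin{equation}\label{eq:sc}
\limsup_{\rho\to\infty}\ \log r_s(\hat F_{V,\rho})\leq\inf_{t\geq1}\frac1t\Pr\Big(t\big(V-\tfrac\lambda2\big)+\tfrac\lambda2-J\Big)\leq\tsup\big(V-\tfrac\lambda2\big).
\end{equation}
\end{theo}

Partial captivity is defined in Definition \ref{def:captive} below. For $d=1$ and $G=U(1)$ it is the property introduced in \cite{Fau11}.

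\begin{theo}\label{th:captive}\textbf{Partial captivity.}
Every non degenerate real analytic map $f$ is partially captive. If $d=1$, so is every $C^\infty$ map of the form (\ref{eq:f}) in some $C^\infty$ neighborhood of $f$.
\end{theo}

\paragraph{Remarks:}
\begin{itemize}
\item Let $d=1$, $E(x)=kx$, and let $\tau_0$ be any analytic function which is not cohomologous to a constant. Then $r_s(\hat F_\nu)\leq1/\sqrt k+o(1)$. This applies to $\tau_0=\cos2\pi x$, whose value at the fixed point $0$ differs from its mean. It proves the bound $1/\sqrt2$ observed numerically in \cite[Figure 2]{Fau11}.

\item The bound (\ref{eq:main}) is optimal in every dimension. Take $E(x)=\ell x$ on $\T^d$ and $\tau_0=\cos 2\pi x^1$, where $x^1$ is the first coordinate. The symbol (\ref{eq:symbol}) below, restricted to $\xi=(\xi^1,0,\dots,0)$, is the one of the case $d=1$. Hence $r_{ess}(\hat F)=1/\sqrt\ell$.

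\item Analyticity cannot be replaced by smoothness. Take $d=1$, $E(x)=kx$ with $k\geq3$, and a smooth nonzero $\tau_0\geq0$ supported in $(0,1/k)$. The map is non degenerate. But $(k-1)^n$ trajectories issued from $\xi=0$ remain on $\xi=0$, and Lemma \ref{lem:symbol} gives $r_{ess}(\hat F)\geq\sqrt{1-1/k}>1/\sqrt k$.

\item The proofs of (\ref{eq:main}) and (\ref{eq:sc}) use only smoothness and partial captivity. Non degenerate analytic pairs $(E,\tau_0)$ are dense among smooth pairs. So in the model of \cite{Fau11}, partial captivity and both bounds hold on an \emph{open} and dense set of smooth pairs.

\item Faure and Weich \cite{FW17} discuss the conjecture that, for $d=1$, the left side of (\ref{eq:sc}) is generically $\frac12\Pr(2(V-J))$. For $d=1$, Theorem \ref{th:sc} gives this upper bound for every non degenerate analytic map if $V=J/2$, and also if $E$ is linear and $V=0$. For nonlinear $E$ and $V=0$, the choice $t=3$ gives $\frac13\Pr(-2J)$, which is two thirds of the conjectured gap. We do not prove the conjecture in general, and we give no lower bound on the resonances. For lower bounds see \cite{Nau}.
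\end{itemize}

\subsection{Correlation functions and suspension semiflows}

Let $f$ be non degenerate and $r>e^{-\lambda_{min}/2}$. By Theorem \ref{th:ess}, the spectral projector $\hat\Pi_r$ of $\hat F$ on $\{|z|\geq r\}$ has finite rank, and
\[
\Big|\int_M\overline{\psi_2}\ (\psi_1\circ f^n)\,dx\,dg-\big(\psi_2,\hat F^n\hat\Pi_r\psi_1\big)\Big|\leq C r^n\,\|\psi_1\|_{H^{-1/2}}\|\psi_2\|_{H^{1/2}} .
\]
Thus finitely many resonances describe all correlation functions, up to an error whose rate depends neither on $\tau$ nor on $G$.

There is a similar statement in continuous time. The resonances of the suspension semiflow of $E$ with roof function $\tau_0>0$ are the numbers $\zeta\in\C$ such that $1$ is a Ruelle resonance of $\varphi\mapsto e^{-\zeta\tau_0}\varphi\circ E$. They form a discrete set, by the analytic Fredholm theorem. Let $\lambda_{flow}:=\min_\mu\big(\int\lambda\,d\mu/\int\tau_0\,d\mu\big)$, where $\mu$ runs over the $E$-invariant probability measures.

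\begin{coro}\label{cor:flow}
Let $E$ and $\tau_0>0$ be real analytic, with $\tau_0$ not cohomologous to a constant. For every $\delta>0$, the semiflow has finitely many resonances in $\{\re\zeta\geq-\lambda_{flow}/2+\delta\}$.
\end{coro}

This is the gap which Tsujii \cite{Tsu08} obtained for $d=1$, linear $E$ and generic $\tau_0$.

\section{Proof of Theorem \ref{th:ess} on the essential spectrum}

In this section and the next one we admit Theorem \ref{th:captive}. The method of this section is the one of \cite{Fau11}. We apply it directly on $M$, so as to treat all representations at once.

\subsection{Inverse branches}

We lift $E$ to a diffeomorphism of $\R^d$. Then $E(x+j)=E(x)+Lj$ for $j\in\Z^d$, where $L$ is an integer matrix with $|\det L|=k$. Let $\cA\ni0$ be a set of representatives of $\Z^d/L\Z^d$. Put $\phi:=E^{-1}$ and $\phi_a(x):=\phi(x+a)$ for $a\in\cA$. These maps are contractions. We fix a closed ball $B\supset[0,1]^d$ which each of them maps into its interior.

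For a word $w=(w_1,\dots,w_n)\in\cA^n$ and $x\in\R^d$, let $x_0=x$ and $x_i=\phi_{w_i}(x_{i-1})$. For a scalar function $W$ on $\T^d$ we write
\[
\phi_w(x):=x_n,\qquad W_w(x):=\sum_{i=1}^nW(x_i),\qquad\tau_w(x):=\tau(x_1)\cdots\tau(x_n),\qquad S_w:=d\tau_w\,\tau_w^{-1}.
\]
We denote by $w|i$ the first $i$ letters of $w$, and by $wv$ the concatenation of two words. Then
\begin{equation}\label{eq:phiw}
\phi_w(x)=\phi^n(x+[w]),\qquad[w]:=w_1+Lw_2+\dots+L^{n-1}w_n ,
\end{equation}
and $w\mapsto[w]$ induces a bijection from $\cA^n$ to $\Z^d/L^n\Z^d$. Moreover
\begin{equation}\label{eq:Sw}
S_{wv}=S_w+\Ad_{\tau_w}\phi_w^*S_v,\qquad S_w=\sum_{i=1}^n\Ad_{\tau_{w|i-1}}\phi_{w|i}^*\beta .
\end{equation}
Since $\|D\phi_w\|\leq e^{-\lambda_w}\leq E_{min}^{-n}$, we have $|S_w|\leq R_0:=\sup|\beta|/(E_{min}-1)$. We will use the classical estimates, valid for smooth real $W$ and uniformly in $n$ and $w$:
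\begin{equation}\label{eq:distortion}
W_w(x)=W_w(0)+O(1)\quad(x\in B),\qquad\sum_{w\in\cA^n}e^{W_w(x)}\asymp e^{n\Pr(W)},\qquad\Pr(-J)=0 .
\end{equation}
Also $\sup_{x,\,w\in\cA^n}W_w(x)=n\tsup(W)+o(n)$.

\subsection{Dynamics on the cotangent space}

We write a covector at $(x,g)$ as $\xi\cdot dx+\langle p,dg\,g^{-1}\rangle$, with $(\xi,p)\in\R^d\times\fg$. Its pull back by $f^n$ to the preimage $(\phi_w(x),\tau_w(x)^{-1}g)$ is given by the \textbf{canonical map}
\begin{equation}\label{eq:F}
F_w(x,\xi,p)=(\phi_w(x),\xi_w,p_w),\qquad
\begin{cases}
\xi_w={}^tD\phi_w(x)^{-1}\big(\xi+\langle p,S_w(x)\rangle\big),\\
p_w=\Ad_{\tau_w(x)}^{-1}p .
\end{cases}
\end{equation}
We omit the variable $g$, which plays no role. We have $F_{wv}=F_v\circ F_w$, $|p_w|=|p|$ and
\begin{equation}\label{eq:expand}
|\xi_w|\geq e^{\lambda_w(x)}\,|\xi+\langle p,S_w(x)\rangle| .
\end{equation}
Fix any $R\geq\max(1,2R_0)$ with $E_{min}(R-R_0)\geq R$. Then for every word $w$,
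\begin{equation}\label{eq:escape}
|p|=1,\ |\xi|>R\quad\Longrightarrow\quad|\xi_w|>R\ \text{ and }\ |\xi_w|\geq\tfrac12e^{\lambda_w(x)}|\xi| .
\end{equation}
So a trajectory which leaves the set $\cZ:=\{(x,\xi,p):|\xi|\leq R,\ |p|=1\}$ never comes back.

\begin{Def}\label{def:captive}
Let
\[
\boxed{\cN(n):=\sup_{(x,\xi,p)\in\cZ}\ \sum_{w\in\cA^n,\ F_w(x,\xi,p)\in\cZ}e^{(\lambda-J)_w(x)}}
\]
The map $f$ is \textbf{partially captive} if $\limsup_{n\to\infty}\frac1n\log\cN(n)\leq0$.
\end{Def}

The sum depends only on $x$ modulo $\Z^d$. For $d=1$ all the weights are $1$, and $\cN(n)$ is the largest number of trajectories issued from one point which are still in $\cZ$ at time $n$.

\subsection{The escape function}

Our escape function is $(|\xi|^2+|p|^2)^{-m/2}$. It is the principal symbol of $\hat A:=(1+\Delta)^{-m/2}$, where $\Delta\geq0$ is the Laplacian of the product metric on $M$. The operator $\hat A$ is unitary from $H^{-m}(M)$ to $L^2(M)$.

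\begin{lem}\label{lem:symbol}
For $m\geq0$, the operator $\hat F_V$ is bounded on $H^{-m}(M)$, and $r_{ess}(\hat F_V)=\lim_n(\sup P^{(n)})^{1/2n}$, where for $(\xi,p)\neq0$
\begin{equation}\label{eq:symbol}
P^{(n)}(x,\xi,p):=\sum_{w\in\cA^n}e^{(2\re V-J)_w(x)}\left(\frac{|\xi|^2+|p|^2}{|\xi_w|^2+|p|^2}\right)^m .
\end{equation}
\end{lem}

\begin{proof}
Let $\hat Q:=\hat A\hat F_V\hat A^{-1}$, so that $\hat Q^{*n}\hat Q^n=\hat A^{-1}(\hat F_V^{*n}\hat A^2\hat F_V^n)\hat A^{-1}$. We have
\[
(\hat F_V^{*n}\psi)(x,g)=\sum_we^{(\overline V-J)_w(x)}\,\psi\big(\phi_w(x),\tau_w(x)^{-1}g\big).
\]
The kernel of $\hat F_V^{*n}\hat A^2\hat F_V^n$ is therefore a sum over pairs of local inverse branches of $f^n$, and it is smooth off the diagonal. Near the diagonal, a pair of distinct branches gives a smooth term. A pair of equal branches gives $\hat A^2$ after a change of variables and multiplication by smooth functions. Hence $\hat Q^{*n}\hat Q^n$ is a classical pseudodifferential operator of order $0$, with principal symbol $P^{(n)}$. In particular $\hat Q$ is bounded on $L^2$.

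The norm modulo compact operators of such an operator is the supremum of the modulus of its principal symbol \cite{See65}. The $C^*$-identity in the Calkin algebra gives $\|\hat Q^n\|_{ess}^2=\sup P^{(n)}$, and $r_{ess}=\lim\|\hat Q^n\|_{ess}^{1/n}$.
\end{proof}

\begin{lem}\label{lem:bound}
If $f$ is partially captive, then on $H^{-m}(M)$
\[
2\log r_{ess}(\hat F_V)\leq\max\big\{\tsup(2\re V-\lambda),\ \Pr(2\re V-J-2m\lambda)\big\}.
\]
\end{lem}

\begin{proof}
Call the two numbers on the right $\gamma_1$ and $\gamma_2$. By homogeneity we may assume $|p|\in\{0,1\}$. If $p=0$, or if $|p|=1$ and $|\xi|>R$, then (\ref{eq:expand}), (\ref{eq:escape}) and (\ref{eq:distortion}) give $P^{(n)}\leq Ce^{n\gamma_2}$.

Now let $(x,\xi,p)\in\cZ$. We group the words $w$ according to the length $i$ of their longest prefix $w'$ such that $F_{w'}(x,\xi,p)\in\cZ$. The sum of $e^{(2\re V-J)_{w'}(x)}$ over these prefixes is at most $\cN(i)e^{i\gamma_1+o(i)}$. If $i<n$, write $w=w'aw''$ with $a\in\cA$. Then $|\xi_{w'a}|>R$, so $|\xi_w|\geq\frac R2\exp\lambda_{w''}(\phi_{w'a}(x))$ by (\ref{eq:escape}). Summing over $a$ and $w''$, we get
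\[
P^{(n)}\leq C\sum_{i=0}^n\cN(i)\,e^{i\gamma_1+o(i)}\,e^{(n-i)\gamma_2}\leq e^{n\max(\gamma_1,\gamma_2)+o(n)} .\qedhere
\]
\end{proof}

\subsection{End of the proof}

Let $V=0$ and $m\geq1/2$. The variational principle gives $\Pr(-J-2m\lambda)\leq\Pr(-J)-2m\lambda_{min}\leq-\lambda_{min}$. If $f$ is non degenerate, Theorem \ref{th:captive} and Lemma \ref{lem:bound} then give (\ref{eq:main}).

If $d=1$, choose $x$ and $w\in\cA^n$ with $J_w(x)\leq n\lambda_{min}+o(n)$. Take $|p|=1$ and $\xi=-\langle p,S_w(x)\rangle$. Then $\xi_w=0$, so $P^{(n)}(x,\xi,p)\geq e^{-n\lambda_{min}-o(n)}$. This gives the equality.

For any $f$ we have $|\xi|\leq|\xi_w|+R_0|p|$. Hence $P^{(n)}\leq C\sum_we^{-J_w}\leq C'$, and $r_{ess}(\hat F)\leq1$. Suppose that $f$ is degenerate. Then there is a nonzero smooth complex one-form $\omega$ on $M$ with $f^*\omega=\theta\omega$ and $|\theta|=1$. In case (a) it is $d\psi$, and in case (b) it is $\langle q,dg\,g^{-1}\rangle-s$. Take a nonzero covector which is the real or the imaginary part of $\omega$ at some point. Its images under all the maps $F_w$ are bounded. At this covector $P^{(n)}\geq c\sum_we^{-J_w}\geq c'>0$, so $r_{ess}(\hat F)=1$. Theorem \ref{th:ess} is proved.

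\section{Proof of Theorem \ref{th:sc} on the semiclassical limit}

The second inequality in (\ref{eq:sc}) is the limit $t\to\infty$. By continuity it is enough to prove the first one for a fixed $t>1$. Put
\[
V_z:=\tfrac\lambda2+z\big(V-\tfrac\lambda2\big),\qquad0\leq\re z\leq t .
\]
For fixed $\rho$, the proof of Lemma \ref{lem:symbol} applies to $\hat F_{V_z,\rho}$ on $H^{-m}(\T^d)$. The unitary factors $\rho(\tau_w)$ cancel in the principal symbol, which is $P^{(n)}(x,\xi,0)$ times the identity. Hence
\[
\log r_{ess}(\hat F_{V_z,\rho})\leq\tfrac12\Pr(2\re V_z-J-2m\lambda).
\]
Fix $m>d/2$ so large that the right side is less than $\min\{0,\Pr(\re V_z-J)\}$ on the whole strip. Let $u_\rho(z)$ be the logarithm of the spectral radius of $\hat F_{V_z,\rho}$ on $H^{-m}(\T^d)$. Then $\log r_s(\hat F_{V,\rho})\leq u_\rho(1)$. We have two bounds on $u_\rho$.

First, an eigenvalue outside the essential radius is an eigenvalue of the transposed operator on $H^m\subset C^0$. The $n$-th power of that operator has norm at most $\sup_x\sum_we^{(\re V_z-J)_w(x)}$ on $C^0$. Therefore
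\begin{equation}\label{eq:gibbs}
u_\rho(z)\leq\Pr(\re V_z-J)\qquad\text{for all $\rho$ and all $z$ in the strip.}
\end{equation}

Secondly, let $\re z=0$. Then $2\re V_z=\lambda$, and Lemma \ref{lem:bound} gives $r_{ess}(\hat F_{V_z})\leq1$ on $H^{-m}(M)$. If $u_\rho(z)>\delta>0$, then $\hat F_{V_z}$ has an eigenvector of type $\rho$ whose eigenvalue has modulus larger than $e^\delta$. Eigenvectors of different types are linearly independent, so this happens for finitely many $\rho$ only. Thus
\begin{equation}\label{eq:line}
\limsup_{\rho\to\infty}u_\rho(z)\leq0\qquad\text{for each $z$ with }\re z=0 .
\end{equation}

By Vesentini's theorem \cite{Ves68}, the logarithm of the spectral radius of a holomorphic family of bounded operators is subharmonic. By (\ref{eq:gibbs}), the functions $u_\rho$ are uniformly bounded above on the strip. So $u_\rho(1)$ is at most the integral of $u_\rho$ over the boundary against the harmonic measure of the point $1$. This measure gives mass $1/t$ to the line $\re z=t$. We use (\ref{eq:gibbs}) on that line, and (\ref{eq:line}) with Fatou's lemma on the other one. We obtain $\limsup_\rho u_\rho(1)\leq\frac1t\Pr(V_t-J)$, which proves Theorem \ref{th:sc}.

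\begin{proof}[Proof of Corollary \ref{cor:flow}]
Take $G=U(1)$ and $\tau=e^{i\tau_0}$. As in (\ref{eq:gibbs}), a resonance $\zeta$ satisfies $\Pr(-\tau_0\re\zeta-J)\geq0$, so $\re\zeta\leq0$. Suppose that the half plane contains infinitely many resonances. Then it contains a sequence of resonances $\zeta_j-i\nu_j$, where the $\nu_j$ are distinct integers and $\zeta_j$ converges to some $\zeta$. For $m$ large, $\hat F_{-\zeta_j\tau_0}$ has a fixed unit vector $\psi_j\in H^{-m}(M)$ in the Fourier mode $\nu_j$. The $\psi_j$ are orthonormal and $\hat F_{-\zeta\tau_0}\psi_j-\psi_j\to0$. Hence $r_{ess}(\hat F_{-\zeta\tau_0})\geq1$. But $\tsup(-2\tau_0\re\zeta-\lambda)\leq-2\delta\min\tau_0<0$. For $m$ large this contradicts Lemma \ref{lem:bound}.
\end{proof}

\section{Proof of Theorem \ref{th:captive} on partial captivity}

\subsection{The sheets of the trapped set}

A \textbf{past} is an infinite sequence $\eps=(\eps_1,\eps_2,\dots)$ of elements of $\cA$. The map $\eps\mapsto([\eps|n])_n$ identifies the set of pasts with the compact abelian group
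\[
\Omega:=\varprojlim\ \Z^d/L^n\Z^d ,
\]
in which $\Z^d$ is dense. For $w\in\cA^n$, the concatenation $w\eps$ is the element $[w]+L^n\eps$.

\begin{lem}\label{lem:sheets}
Let $E$ and $\tau$ be smooth. The limits
\[
S_\eps:=\lim_nS_{\eps|n},\qquad U_\eps:=\lim_n\tau_{\eps|n}\,\tau_{\eps|n}(0)^{-1}
\]
exist in $C^\infty(\R^d)$, uniformly in $\eps$. They satisfy $dU_\eps=S_\eps U_\eps$ and $U_\eps(0)=1$. For every $r$,
\begin{equation}\label{eq:tail}
\|S_\eps-S_{\eps|n}\|_{C^r(B)}\leq C_r\,e^{-\lambda_{\eps|n}(0)} .
\end{equation}
If $E$ and $\tau$ are analytic, the $S_\eps$ extend to uniformly bounded holomorphic functions on a fixed complex neighborhood of $\R^d$, and the $U_\eps$ are analytic.
\end{lem}

\begin{proof}
We claim that $\|D^rx_i\|\leq C_re^{-\lambda_{\eps|i}(x)}$ for $r\geq1$, where $x_i=\phi_{\eps|i}(x)$. This is true for $r=1$. If it is true up to order $r-1$, the chain rule gives
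\[
\|D^rx_i\|\leq e^{-\lambda(x_i)}\|D^rx_{i-1}\|+Ce^{-2\lambda_{\eps|i}(x)} .
\]
So $e^{\lambda_{\eps|i}(x)}\|D^rx_i\|$ increases by $O(E_{min}^{-i})$ at step $i$, and the claim follows. The derivatives of positive order of $\tau(x_i)$ are then $O(E_{min}^{-i})$. As these matrices are unitary, the products $\tau_{\eps|i}$ are uniformly bounded in every $C^r$. Hence the $i$-th term of the sum (\ref{eq:Sw}) is $O(e^{-\lambda_{\eps|i}(x)})$, and so are its derivatives. This gives the convergence of $S_{\eps|n}$ and (\ref{eq:tail}). The matrix $\tau_{\eps|n}\tau_{\eps|n}(0)^{-1}$ solves $dU=S_{\eps|n}U$ with $U(0)=1$, so it converges too.

In the analytic case, since $D\phi$ is periodic, $\phi$ extends holomorphically to a tube around $\R^d$ on which $\|D\phi\|\leq c<1$. There $|\mathrm{Im}\,x_i|\leq c^i|\mathrm{Im}\,x|$, so $\|\tau(x_i)^{\pm1}\|\leq1+Cc^i$ if the tube is thin. The series (\ref{eq:Sw}) thus converges uniformly on the tube. Finally $U_\eps$ solves a linear equation with analytic coefficients.
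\end{proof}

From (\ref{eq:phiw}) and (\ref{eq:Sw}) we get, for $j\in\Z^d$, a word $w$ and $a\in\cA$,
\begin{align}
S_\eps(x+j)&=S_{\eps+j}(x), & U_\eps(x+j)&=U_{\eps+j}(x)\,U_\eps(j),\label{eq:transl}\\
S_{w\eps}&=S_w+\Ad_{\tau_w}\phi_w^*S_\eps, & U_{a\eps}(x)&=\tau(\phi_ax)\,U_\eps(\phi_ax)\,\kappa(a,\eps)^{-1},\label{eq:renorm}
\end{align}
where $\kappa(a,\eps):=\tau(\phi_a0)U_\eps(\phi_a0)\in G$ does not depend on $x$.

By (\ref{eq:expand}), if the trajectory $F_{\eps|n}(x,\xi,p)$ stays in $\cZ$ for all $n$, then
\begin{equation}\label{eq:sheet}
\xi=-\langle p,S_\eps(x)\rangle .
\end{equation}
The \textbf{trapped set} is the union over $\eps\in\Omega$ of the \textbf{sheets} (\ref{eq:sheet}). We compare two sheets by means of the function
\[
D_{\eps,\eps',q}(y):=\big\langle\Ad_{U_\eps(y)}q,\ S_\eps(y)-S_{\eps'}(y)\big\rangle\in\R^d,\qquad y\in\R^d,\quad q\in\fg .
\]
The next proposition says that if this function vanishes identically, the two backward orbits stay on common level sets of a fixed function. It is proved in Section \ref{sec:sheets}.

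\begin{prop}\label{prop:coincide}
Let $f$ be real analytic and non degenerate, and let $\mathcal O\subset\fg$ be a nonzero adjoint orbit. There are a subgroup $\Gamma\subset\Omega$, a $\Z^d$-periodic function $\Psi:\R^d\to\R$ and a real analytic function $\Theta\not\equiv0$ on $\R^d$ such that:
\begin{enumerate}
\item If $q\in\mathcal O$ and $D_{\eps,\eps',q}\equiv0$, then $\eps'-\eps\in\Gamma$.
\item If $\eps'-\eps\in\Gamma$, then $\Psi\circ\phi_{\eps|n}=\Psi\circ\phi_{\eps'|n}$ for every $n$.
\item On $\{\Theta\neq0\}$, the function $\Psi$ is analytic and $d\Psi\neq0$.
\item If $d=1$, then $\Gamma=\{0\}$.
\end{enumerate}
\end{prop}

\subsection{Counting words near a hypersurface}

\begin{lem}\label{lem:count}
For all $c,C>0$ there is $C'$ with the following property. Let $n\geq1$, let $\sigma_1,\sigma_2\geq0$, and let $u$ be a real function with $\|u\|_{C^2(B)}\leq C$. Consider the words $w\in\cA^n$ such that $\lambda_w(0)\geq\sigma_1$, $J_w(0)\leq\sigma_2$, and $\phi_w(B)$ contains a point $y$ with
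\[
|u(y)|\leq Ce^{-\sigma_1},\qquad|du(y)|\geq c .
\]
Their number is at most $C'e^{\sigma_2-\sigma_1}$.
\end{lem}

\begin{proof}
By (\ref{eq:phiw}), the sets $\phi_w([0,1)^d)\subset B$ are disjoint. By (\ref{eq:distortion}), each of those considered has volume at least $C_1^{-1}e^{-\sigma_2}$, and $\phi_w(B)$ has diameter at most $C_1e^{-\sigma_1}$. This gives the result if $\sigma_1$ is bounded. If $\sigma_1$ is large, these sets lie in
\[
\{y\in B:\ |u(y)|\leq C_2e^{-\sigma_1},\ |du(y)|\geq c/2\}.
\]
Cut $B$ by a grid of cubes whose side depends only on $c$, $C$ and $d$. If the side is small, then on each piece which meets this set, one partial derivative of $u$ has modulus at least $c/(4\sqrt d)$. By Fubini's theorem the set has volume $O(e^{-\sigma_1})$, and the result follows.
\end{proof}

\subsection{Folding entropy}

For $\mathbf a=(a_0,a_1,\dots)\in\cA^{\mathbb N}$, let $x(\mathbf a):=\lim_n\phi_{a_0}\circ\dots\circ\phi_{a_n}(0)\in B$. Every point of $\T^d$ has a lift of this form, by compactness, because for each $n$ the sets $\phi_w([0,1]^d)$ with $w\in\cA^n$ cover $\T^d$. Consider the compact space
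\[
X:=\cA^{\mathbb N}\times\{|\xi|\leq R\}\times\{|p|=1\}.
\]
We let $F_a$ act on $(\mathbf a,\xi,p)$ by putting the letter $a$ in front of $\mathbf a$ and applying (\ref{eq:F}) at $x=x(\mathbf a)$. For $z\in X$ with first letter $a_0$, define $Tz$ by $F_{a_0}(Tz)=z$. By (\ref{eq:escape}), $T$ is a continuous map from $X$ to $X$. We regard $W:=\lambda-J$ as a function on $X$. Then
\[
\cN(n)=\sup_{z\in X}\ \sum_{z'\in T^{-n}(z)}\exp\sum_{i=0}^{n-1}W(T^iz').
\]
For a probability measure $\mu$ on $X$, invariant or not, let
\[
\Phi(\mu):=H_\mu(a_0\,|\,Tz)
\]
be the conditional entropy of the first letter of $z$ given the point $Tz$. This is Ruelle's \textbf{folding entropy} \cite{Rue96}. The next lemma is one half of a known variational principle (see \cite{WZ21} for the case $W=0$). We give the short proof.

\begin{lem}\label{lem:var}
There is an ergodic $T$-invariant probability measure $\mu$ such that
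\[
\limsup_n\tfrac1n\log\cN(n)\leq\Phi(\mu)+\int W\,d\mu .
\]
\end{lem}

\begin{proof}
We have $\Phi(\mu)=\inf_\pi\int-\log\pi(a_0,Tz)\,d\mu(z)$, where $\pi$ runs over the continuous positive functions on $\cA\times X$ with $\sum_a\pi(a,\cdot)=1$. Indeed, each integral is at least $\Phi(\mu)$ by Jensen's inequality. Conversely, one approximates the conditional probabilities almost everywhere by continuous ones, and mixes them with a small multiple of the uniform distribution. It follows that $\Phi$ is concave and upper semicontinuous.

Choose $z$ at which the sum defining $\cN(n)$ is at least $\cN(n)/2$. Let $\sigma$ be the probability measure on $T^{-n}(z)$ whose weights are proportional to the terms of this sum. A point is determined by its image under $T$ and its first letter, so $H(T^i_*\sigma)=H(T_*^{i+1}\sigma)+\Phi(T^i_*\sigma)$. Also $H(T^n_*\sigma)=0$. With $\mu_n:=\frac1n\sum_{i<n}T^i_*\sigma$, concavity gives
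\[
\log\frac{\cN(n)}2\leq H(\sigma)+n\int W\,d\mu_n\leq n\Big(\Phi(\mu_n)+\int W\,d\mu_n\Big).
\]
A suitable weak limit $\mu$ of the $\mu_n$ is invariant and satisfies the inequality of the lemma. The ergodic component of a point $z$ is a function of $Tz$, so $\Phi(\mu)$ is the average of $\Phi$ over the ergodic components. One of them satisfies the inequality too.
\end{proof}

We now fix an ergodic measure $\mu$, and write $\Phi:=\Phi(\mu)$, $\bar J:=\int J\,d\mu$ and $\bar\lambda:=\int\lambda\,d\mu$. By Lemma \ref{lem:var}, the first part of Theorem \ref{th:captive} will follow from the inequality
\begin{equation}\label{eq:goal}
\boxed{\Phi\leq\bar J-\bar\lambda}
\end{equation}

\subsection{Two pasts for one point}

Let $(z_i)_{i\in\Z}$, with $z_{i+1}=Tz_i$, be the natural extension of $\mu$. It is a stationary ergodic process. Let $a_i$ be the first letter of $z_i$, and let $h$ be the entropy of the process $(a_i)$. We write
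\[
z_0=\big((a_0,a_1,\dots),\xi,p\big),\qquad x:=x(a_0,a_1,\dots),\qquad\eps:=(a_{-1},a_{-2},\dots),\qquad q:=\Ad_{U_\eps(x)}^{-1}p .
\]
Since $F_{\eps|n}(z_0)=z_{-n}\in X$ for all $n$, Eq.(\ref{eq:sheet}) holds almost surely.

If $G$ is abelian, $q$ is almost surely constant. In general we need to know that $q$ carries no information on the future.

\begin{lem}\label{lem:inv}
For every $n$, the variables $q$ and $(a_0,\dots,a_{n-1})$ are conditionally independent given $\eps$.
\end{lem}

\begin{proof}
Let $x^{(n)},p^{(n)},\eps^{(n)},q^{(n)}$ be the same variables for the process shifted by $n$. Then $\eps^{(1)}=a_0\eps$, $x=\phi_{a_0}(x^{(1)})$ and $p^{(1)}=\Ad_{\tau(x)}p$. So (\ref{eq:renorm}) gives $q^{(1)}=\Ad_{\kappa(a_0,\eps)}q$. By induction, $q^{(n)}$ is the image of $q$ by an orthogonal map which depends only on $\eps^{(n)}=(a_{n-1},\dots,a_0,a_{-1},\dots)$.

For $l\geq1$, consider the martingale $M_n:=\EE[q^{\otimes l}\,|\,\eps^{(n)}]$ in the Euclidean space $\fg^{\otimes l}$. We have $|M_n|=|\EE[(q^{(n)})^{\otimes l}\,|\,\eps^{(n)}]|$, and the law of this variable does not depend on $n$. Hence $\EE|M_n-M_0|^2=\EE|M_n|^2-\EE|M_0|^2=0$. A measure on the unit sphere is determined by its moments. So $q$ has the same conditional law given $\eps^{(n)}$ as given $\eps$.
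\end{proof}

We now draw a \textbf{second past} $\eps'$. Conditionally on $z_0$, it is independent of $\eps$ and has the same law as $\eps$. Then $(z_0,\eps')$ has the law of $(z_0,\eps)$, so (\ref{eq:sheet}) holds for $\eps'$ too. Writing $D:=D_{\eps,\eps',q}$, we obtain
\begin{equation}\label{eq:zero}
D(x)=\langle p,S_\eps(x)-S_{\eps'}(x)\rangle=0\qquad\text{almost surely.}
\end{equation}

Fix $0<\delta<\bar\lambda$. For $n\geq1$ consider the two random words
\[
v:=(a_{n-1},\dots,a_0),\qquad w':=\eps'|n .
\]
Both have the law of $\eps|n$, and $x\in\phi_v(B)$. Let $\pi_n^+(\cdot\,|\eps)$ be the conditional law of $v$ given $\eps$. Let $\pi_n^-(\cdot\,|z_0)$ be the conditional law of $w'$ given $z_0$. Let $\cW_n$ be the set of words $w\in\cA^n$ such that
\[
\lambda_w(0)\geq n(\bar\lambda-\delta),\qquad J_w(0)\leq n(\bar J+\delta),\qquad\PP(v=w)\geq e^{-n(h+\delta)} .
\]
It has at most $e^{n(h+\delta)}$ elements. Let $\cG_n$ be the event on which both of the following hold:
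\begin{align}
v&\in\cW_n\quad\text{and}\quad\pi_n^+(v|\eps)\leq e^{-n(h-\delta)},\label{eq:future}\\
w'&\in\cW_n\quad\text{and}\quad\pi_n^-(w'|z_0)\leq e^{-n(\Phi-\delta)} .\label{eq:past}
\end{align}
Then $\PP(\cG_n)\to1$. Indeed, $\PP(v\in\cW_n)=\PP(w'\in\cW_n)\to1$ by the theorems of Birkhoff and Shannon--McMillan. Next, knowing $(z_0,a_{-1},\dots,a_{-i})$ is the same as knowing $z_{-i}$. So the chain rule for conditional probabilities gives
\[
\pi_n^+(v|\eps)=\prod_{i=0}^{n-1}\PP(a_i\,|\,a_{i-1},a_{i-2},\dots),\qquad\pi^-_n\big((\eps|n)\,\big|\,z_0\big)=\prod_{i=1}^n\PP(a_{-i}\,|\,z_{-i+1}).
\]
The logarithms of these products are Birkhoff sums, with means $-nh$ and $-n\Phi$. The ergodic theorem gives the two remaining conditions.

The conditional law of $w'$ given $(z_0,\eps)$ is $\pi_n^-(\cdot\,|z_0)$. So if $\cV\subset\cA^n$ is a random set which depends only on $(z_0,\eps)$, then (\ref{eq:past}) gives
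\begin{equation}\label{eq:key}
\PP\big(\cG_n\cap\{w'\in\cV\}\big)\leq e^{-n(\Phi-\delta)}\ \EE(\sharp\cV).
\end{equation}
We will choose $\cV$ so that the left side stays away from $0$. We say that $D$ is flat at $x$ if all its derivatives vanish there.

\paragraph{Case 1: with positive probability, $D$ is not flat at $x$.}
By (\ref{eq:zero}), the lowest order of a nonzero derivative of $D$ at $x$ is at least one. Consider the derivatives of the preceding order. There are countably many of them, so we can find a component $D_l$, a multi-index $\alpha$ and $c>0$ such that the event
\[
\mathcal B:=\big\{\partial^\alpha D_l(x)=0,\ \ |d\,\partial^\alpha D_l(x)|\geq2c\big\}
\]
has positive probability. For $w\in\cW_n$, define the function
\[
u^w:=\partial^\alpha\big\langle\Ad_{U_\eps}q,\ S_\eps-S_w\big\rangle_l .
\]
It depends only on $(\eps,q,w)$, and it is uniformly bounded in $C^2(B)$. By (\ref{eq:tail}), for $n$ large, on $\mathcal B\cap\cG_n$ the word $w=w'$ satisfies
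\begin{equation}\label{eq:near}
|u^w(x)|\leq Ce^{-n(\bar\lambda-\delta)},\qquad|du^w(x)|\geq c .
\end{equation}
If (\ref{eq:future}) holds, let $\cV$ be the set of $w\in\cW_n$ which satisfy (\ref{eq:near}). Otherwise let $\cV$ be empty. Then $w'\in\cV$ on $\mathcal B\cap\cG_n$.

Fix $w\in\cW_n$ and condition on $(\eps,q)$, so that the function $u^w$ is fixed. By Lemma \ref{lem:inv}, the conditional law of $v$ is still $\pi_n^+(\cdot\,|\eps)$. Since $x\in\phi_v(B)$, Lemma \ref{lem:count} shows that the event $w\in\cV$ leaves at most $C'e^{n(\bar J-\bar\lambda+2\delta)}$ possible values for $v$. By (\ref{eq:future}), each of them has conditional probability at most $e^{-n(h-\delta)}$. We sum over $w\in\cW_n$, and the entropy $h$ cancels:
\[
\EE(\sharp\cV)\leq e^{n(h+\delta)}\cdot C'e^{n(\bar J-\bar\lambda+2\delta)}\cdot e^{-n(h-\delta)}=C'e^{n(\bar J-\bar\lambda+4\delta)} .
\]
Now (\ref{eq:key}) gives $\PP(\mathcal B)-o(1)\leq C'e^{n(\bar J-\bar\lambda-\Phi+5\delta)}$. We let $n\to\infty$ and then $\delta\to0$, and obtain (\ref{eq:goal}). This case uses only the smoothness of $f$.

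\paragraph{Case 2: almost surely, $D$ is flat at $x$.}
Then $D\equiv0$ by analyticity. The adjoint orbit of $p$ is preserved by $T$, so by ergodicity it is almost surely a fixed orbit $\mathcal O$, which contains $q$. Let $\Gamma,\Psi,\Theta$ be given by Proposition \ref{prop:coincide}. Then $\eps'\in\eps+\Gamma$ almost surely.

The function $\Theta$ is nowhere flat. So $B$ is a countable union of compact sets $Q$ of the two following kinds, where $c>0$ is rational. To each of them we attach a smooth function $u$ with $du\neq0$ on $Q$.
\begin{itemize}
\item $Q=\{y\in B:\partial^\alpha\Theta(y)=0,\ |d\,\partial^\alpha\Theta(y)|\geq c\}$, and $u=\partial^\alpha\Theta$.
\item $Q=\{y\in B:|\Theta(y)|\geq c\}$, and $u$ is a smooth function equal to $\Psi$ near $Q$.
\end{itemize}
Choose $Q$ with $\PP(x\in Q)>0$. Let $\cV$ be the set of words $w\in\cW_n$ which are prefixes of elements of $\eps+\Gamma$ and satisfy $\phi_w(x)\in Q$. The points $\phi_w(x)$ with $w\in\cV$ lie on a single level set of $u$. This is clear for the first kind of set, and it is item 2 of Proposition \ref{prop:coincide} for the second kind. Lemma \ref{lem:count}, applied to $u$ minus a constant, gives $\sharp\cV\leq C'e^{n(\bar J-\bar\lambda+2\delta)}$.

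By stationarity, $\phi_{w'}(x)$ has the law of $x$. So (\ref{eq:key}) gives
\[
\PP(x\in Q)-o(1)\leq C'e^{n(\bar J-\bar\lambda-\Phi+3\delta)},
\]
and (\ref{eq:goal}) follows again. This proves the first part of Theorem \ref{th:captive}.

\subsection{Smooth perturbations}

Let $d=1$, and let $f$ be analytic and non degenerate. By items 1 and 4 of Proposition \ref{prop:coincide}, $D_{\eps,\eps',q}$ is nowhere flat if $\eps\neq\eps'$ and $|q|=1$. By compactness there are $r$ and $c>0$ such that
\[
\sum_{i=0}^r\big|D^{(i)}_{\eps,\eps',q}(y)\big|\geq c\qquad\text{whenever }\eps_1\neq\eps_1',\ |q|=1,\ y\in B .
\]
The convergence in $C^r(B)$ in Lemma \ref{lem:sheets} is uniform on a $C^\infty$ neighborhood of $(E,\tau)$. So this inequality remains true, with $c/2$, for all nearby smooth maps. For such a map, Lemma \ref{lem:var} and Case 1 apply without change. In Case 2 we must have $\eps_1'=\eps_1$ almost surely. These two letters are conditionally independent given $z_0$, so $a_{-1}$ is a function of $z_0$. Hence $\Phi=0$, which is (\ref{eq:goal}). Theorem \ref{th:captive} is proved.

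\section{Proof of Proposition \ref{prop:coincide} on coinciding sheets}\label{sec:sheets}

\subsection{Density of the unstable leaves}

The following lemma is proved by a classical argument on group extensions, compare \cite{Bri75}.

\begin{lem}\label{lem:dense}
If $f$ is non degenerate, then for every $\eps\in\Omega$ the set $\{(\eps+j,U_\eps(j)):j\in\Z^d\}$ is dense in $\Omega\times G$.
\end{lem}

\begin{proof}
Let $\widetilde M$ be the compact quotient of $\R^d\times\Omega\times G$ by the relations $(x+j,\eps,g)\sim(x,\eps+j,g)$, $j\in\Z^d$. By (\ref{eq:transl}), $\R^d$ acts on $\widetilde M$ by
\[
t\cdot(x,\eps,g):=\big(x+t,\ \eps,\ U_\eps(x+t)U_\eps(x)^{-1}g\big).
\]
The map $\tilde f(x,\eps,g):=(E(x),L\eps,\tau(x)g)$ is a homeomorphism of $\widetilde M$. It sends orbits onto orbits, by (\ref{eq:renorm}) with $a=0$. The action and $\tilde f$ both commute with right multiplication by $G$. It is enough to show that the action is minimal. Indeed, the orbit of $(0,\eps,1)$ then accumulates at every point $(0,\eta,g)$, which gives the lemma.

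Let $Y$ be a minimal closed invariant set, and let $G_0:=\{g\in G:Yg=Y\}$. The action on $\widetilde M/G$ is minimal, because $\Z^d$ is dense in $\Omega$. So the minimal sets $Yg$ cover $\widetilde M$, and two of them are equal or disjoint. We get a continuous map $\pi:\widetilde M\to G_0\backslash G$, equal to $G_0g$ on $Yg$. The set $\tilde f(Y)$ is minimal, so it is $Yg_1$ for some $g_1\in G$. Then $\pi\circ\tilde f=G_0g_1g$ on $Yg$, and in particular $g_1G_0g_1^{-1}\subset G_0$.

Suppose that $G_0\neq G$. By the Peter--Weyl theorem, some nontrivial irreducible representation has nonzero left $G_0$-invariant matrix coefficients. Left translation by $g_1$ acts unitarily on the finite dimensional space of these functions. Let $\psi_0$ be an eigenvector. It is smooth and non constant. The continuous function $\psi:=\psi_0\circ\pi$ satisfies $\psi\circ\tilde f=\theta\psi$ with $|\theta|=1$.

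The points $\tilde f^n(x,\eps,g)$ and $\tilde f^n(x,0,g)$ differ by the translation $L^n\eps$, which tends to $0$ in $\Omega$. By uniform continuity, $\psi$ does not depend on $\eps$, so it is a function on $M$. It is constant on orbits, so $\psi(x,g)=\psi(0,U_0(x)^{-1}g)$. Also $\psi(0,\cdot)$ is a left translate of $\psi_0$. Thus $\psi$ is smooth and non constant, and (a) of Definition \ref{def:deg} holds. This contradiction shows that $G_0=G$, that is, $Y=\widetilde M$.
\end{proof}

\subsection{The group of periods}

Let $\fa\neq0$ be the linear span of $\mathcal O$. It is an ideal of $\fg$, and $[\fa,\fa^\perp]=0$. The orthogonal projection $\Pi:\fg\to\fa$ commutes with $\Ad$. We define
\[
\Gamma:=\{\gamma\in\Omega:\ \Pi S_{\eta+\gamma}=\Pi S_\eta\ \text{ for all }\eta\in\Omega\}.
\]
Suppose that $D_{\eps,\eps+\gamma,q}\equiv0$ with $q\in\mathcal O$. We evaluate at $x+j$ and use (\ref{eq:transl}):
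\[
\big\langle\Ad_{U_{\eps+j}(x)U_\eps(j)}q,\ S_{\eps+j}(x)-S_{\eps+j+\gamma}(x)\big\rangle=0 .
\]
By Lemma \ref{lem:dense} and continuity, $\langle\Ad_gq,S_\eta(x)-S_{\eta+\gamma}(x)\rangle=0$ for all $g$, $\eta$ and $x$. So $\gamma\in\Gamma$. This proves item 1.

\subsection{Fourier coefficients with respect to the past}

Every character $\chi$ of $\Omega$ is trivial on $L^n\Omega$ for some $n$, and has finite order. For $\chi\neq1$ let
\[
s_\chi(x):=\int_\Omega\overline{\chi(\eta)}\ \Pi S_\eta(x)\,d\eta .
\]
This is a linear map from $\C^d$ to the complexification $\fa_\C$, and it depends analytically on $x\in\R^d$. By (\ref{eq:transl}),
\begin{equation}\label{eq:quasi}
s_\chi(x+j)=\chi(j)\,s_\chi(x),\qquad j\in\Z^d .
\end{equation}

\begin{lem}\label{lem:infinite}
Infinitely many of the functions $s_\chi$ are not identically zero.
\end{lem}

\begin{proof}
Otherwise there is $n$ such that $\Pi S_{w\eta}$ does not depend on $\eta$, for $w\in\cA^n$. As $\phi_w$ is a diffeomorphism of $\R^d$, (\ref{eq:renorm}) shows that $\Pi S_\eta$ does not depend on $\eta$. By (\ref{eq:transl}) it is $\Z^d$-periodic.

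If $\fa$ is abelian, it is central. Take $q\in\fa\setminus\{0\}$ and $s:=\langle q,S_\eta\rangle$. This form is closed, since it is the pull back by $U_\eta$ of the bi-invariant form $\langle q,dg\,g^{-1}\rangle$. Eq.(\ref{eq:renorm}) with $w=(0)$ gives $s=\phi^*(\langle q,\beta\rangle+s)$. This is (b) of Definition \ref{def:deg}, a contradiction.

If $\fa$ is not abelian, let $\mathsf H$ be the restriction of $\Ad_{U_\eta}$ to $\fa$. It solves $d\mathsf H=\mathrm{ad}(\Pi S_\eta)\mathsf H$ with $\mathsf H(0)=1$, so it does not depend on $\eta$. By (\ref{eq:transl}), $\mathsf H(i+j)=\mathsf H(i)\mathsf H(j)$ for $i,j\in\Z^d$. So the $\mathsf H(j)$ commute with each other. By Lemma \ref{lem:dense} they are dense in the group $\Ad(G)|_\fa$, which is not abelian. This is again a contradiction.
\end{proof}

\subsection{The invariant function}

Choose $N>d\dim\fa$ distinct nontrivial characters $\chi_1,\dots,\chi_N$ such that $s_i:=s_{\chi_i}\not\equiv0$. Let $\mathsf P(x)$ be the orthogonal projector onto the range of
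\[
\mathbf s(x):=(s_1(x),\dots,s_N(x)):\ \C^d\to\fa_\C^N .
\]
It has blocks $\mathsf P_{il}(x)\in\mathrm{End}(\fa_\C)$, and we put $b_{il}(x):=\mathrm{Tr}\,\mathsf P_{il}(x)$. Let $r\leq d$ be the maximal rank of $\mathbf s$. Choose a matrix $\mathbf t$ formed by $r$ columns of $\mathbf s$ such that $\Psi_0:=\det(\mathbf t^*\mathbf t)\not\equiv0$. On the dense open set $\{\Psi_0\neq0\}$ we have $\mathsf P=\mathbf t(\mathbf t^*\mathbf t)^{-1}\mathbf t^*$. So on this set, each $b_{il}$ is the quotient by $\Psi_0$ of a function which is analytic on $\R^d$.

Take a point where $\Psi_0$ and all the $s_i$ are nonzero. Let $e^1,\dots,e^r$ be an orthonormal basis of the range of $\mathbf s$ at this point, with components $e^\alpha_i\in\fa_\C$. Then $(b_{il})$ is the Gram matrix of the $N$ vectors $(e^1_i,\dots,e^r_i)\in\fa_\C^r$. These vectors are nonzero and $N>r\dim\fa$, so they are not pairwise orthogonal. Hence there are $i\neq l$ such that $b:=b_{il}$ is nonzero at this point. Let $\chi:=\chi_i\overline{\chi_l}\neq1$, and let $\ell$ be the order of $\chi$. By (\ref{eq:quasi}),
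\begin{equation}\label{eq:bquasi}
b(x+j)=\chi(j)\,b(x)\qquad\text{for all }x\in\R^d,\ j\in\Z^d .
\end{equation}

The periodic function $b^\ell$ is not constant on $\{\Psi_0\neq0\}$. Indeed, write $b=\Psi_1/\Psi_0$ there. If $\Psi_1^\ell-c^\ell\Psi_0^\ell\equiv0$, then one of the linear factors of this expression vanishes identically, by analyticity. Then $b$ is a nonzero constant on a dense open set. This contradicts (\ref{eq:bquasi}), because $\chi$ is nontrivial on the dense subgroup $\Z^d$.

Let $\Psi$ be the real or the imaginary part of $b^\ell$, chosen to be non constant on $\{\Psi_0\neq0\}$. On that set $\Psi=\Psi_2/\Psi_0^\ell$, with $\Psi_2$ real analytic on $\R^d$. The function
\[
\Theta:=\Psi_0\,\big|\Psi_0^\ell\,d\Psi_2-\Psi_2\,d(\Psi_0^\ell)\big|^2
\]
is not identically zero, since otherwise $\Psi_2$ would be a constant multiple of $\Psi_0^\ell$ on a ball, and hence everywhere. This proves item 3.

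Now let $\eps'-\eps=\gamma\in\Gamma$. Write $\eps=w\eta_0$ and $\eps'=w'(\eta_0+\gamma')$, with $w,w'\in\cA^n$. Then $w\eta+\gamma=w'(\eta+\gamma')$ for \emph{every} $\eta\in\Omega$. Fix $x$, and let $y=\phi_w(x)$ and $y'=\phi_{w'}(x)$. The definition of $\Gamma$ and (\ref{eq:renorm}) give
\[
\Pi S_w(x)+\Ad_{\tau_w(x)}\Pi S_\eta(y)\,D\phi_w(x)=\Pi S_{w'}(x)+\Ad_{\tau_{w'}(x)}\Pi S_{\eta+\gamma'}(y')\,D\phi_{w'}(x).
\]
We integrate against $\overline{\chi_\alpha(\eta)}$, for $\alpha=1,\dots,N$. The terms which do not depend on $\eta$ disappear, and we get
\[
s_\alpha(y)\,D\phi_w(x)=\chi_\alpha(\gamma')\ \mathsf O\,s_\alpha(y')\,D\phi_{w'}(x),\qquad\mathsf O:=\Ad_{\tau_w(x)^{-1}\tau_{w'}(x)} .
\]
The matrices $D\phi_w$ and $D\phi_{w'}$ are invertible. So the range of $\mathbf s(y)$ is the image of the range of $\mathbf s(y')$ by the block diagonal unitary map with blocks $\chi_\alpha(\gamma')\mathsf O$. Hence $\mathsf P_{il}(y)=\chi(\gamma')\,\mathsf O\,\mathsf P_{il}(y')\,\mathsf O^{-1}$. Taking traces, we get $b(y)=\chi(\gamma')b(y')$, and so $\Psi(y)=\Psi(y')$. This proves item 2.

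Finally let $d=1$. The function $\Theta$ has finitely many zeros in $[0,1]$, and $\Psi$ is strictly monotone between them. So the level sets of $\Psi$ in $\T^1$ have bounded cardinality. For $\gamma\in\Gamma$, the points $\phi_{\gamma|n}(0)$ lie on one level set, and distinct words $\gamma|n$ give distinct points of $\T^1$. As this holds for every $n$, the group $\Gamma$ is finite. But $\Omega$ is the group of $k$-adic integers, which has no torsion. So $\Gamma=\{0\}$. Proposition \ref{prop:coincide} is proved.

\appendix

\section{Degenerate maps}\label{app}

We recall why Definition \ref{def:deg} reduces to familiar conditions in the two main examples. We use the fact that $E$ is topologically mixing, so that its continuous eigenfunctions are constant.

\paragraph{The circle.}
Let $G=U(1)$ and $\tau=e^{i\tau_0}$. If $\tau_0=\eta\circ E-\eta+const$ with $\eta$ smooth, then (b) holds with $s$ proportional to $d\eta$. Conversely, (b) means that $d\tau_0=E^*s-s$ for some closed form $s$. The matrix $L$ is expanding, so $E^*-1$ is injective on $H^1(\T^d,\R)$. Hence $s=d\eta$, and $\tau_0=\eta\circ E-\eta+const$.

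If (a) holds, then $\psi$ has a nonzero Fourier mode $u(x)g^\nu$ with $\nu\neq0$, and $(u\circ E)\,e^{i\nu\tau_0}=\theta u$. So $|u|$ is invariant, hence constant. The logarithmic derivative of this equation gives (b).

\paragraph{Semisimple groups.}
If $G$ is semisimple, (b) cannot hold. Suppose that $f$ is topologically transitive. Then a smooth eigenfunction has constant modulus, and the quotient of two eigenfunctions with the same eigenvalue is constant. So $G$ acts on each eigenspace by a character, which is trivial. Every eigenfunction therefore depends only on $x$, and is constant. Thus $f$ is non degenerate.

\end{document}
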